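\documentclass[10pt]{amsart}
\usepackage{amssymb, booktabs}

\title[Homogeneity of PCF polynomial endomorphisms]{Homogeneity of post-critically finite polynomial endomorphisms of $\mathbb{A}^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\poly}[2]{\operatorname{Poly}^{#1}_{#2}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{abstract}
Post-critically finite (PCF) polynomials in one variable are plentiful, but very few constructions are known in several variables. We show that, outside of an explicit exceptional locus, there is only one. Let $N\geq 2$, and let $f:\AA^N\to\AA^N$ be a PCF polynomial map which extends to an endomorphism of $\PP^N$. If the induced map on the hyperplane at infinity has no totally invariant hypersurface, then $f$ is homogeneous after a translation. This holds in characteristic zero and in large positive characteristic. We also classify completely the PCF polynomial skew products of $\AA^2$ of every degree, and the PCF quadratic polynomial endomorphisms of $\AA^2$.
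\end{abstract}
\maketitle

\section{Introduction}

In one complex variable, the polynomials whose critical points all have finite orbits are both abundant and well understood. They are Zariski dense in every degree, and they are classified by their Hubbard trees~\cite{poirier}. In several variables the list of known examples is short. It consists of products and their variants, symmetric products~\cite{ueda}, generalized Chebyshev maps~\cite{veselov}, and cones over maps of projective space such as those in~\cite{fs, koch}. This paper concerns the problem of determining all examples.

Let $k$ be an algebraically closed field, and let $f=(f_1, ..., f_N):\AA^N\to\AA^N$ be a polynomial map of degree $d\geq 2$ over $k$, with homogeneous part $F$ of degree $d$. As in~\cite{bj}, we call $f$ a \emph{regular polynomial endomorphism} if $F^{-1}(0)=\{0\}$, and we write $\poly{N}{d}$ for the variety of such maps. In this case $f$ extends to $\PP^N$, and $F$ induces an endomorphism $g$ of the hyperplane at infinity $H\cong\PP^{N-1}$. If $C\subseteq \AA^N$ is the hypersurface $\det Df=0$, then $f$ is \emph{post-critically finite} (PCF) when
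\[P=f(C)\cup f^2(C)\cup f^3(C)\cup\cdots\]
is an algebraic hypersurface. We will say that $f$ is \emph{exceptional} if there is a non-empty hypersurface $W\subseteq H$, possibly reducible, with $g^{-1}(W)=W$. For $N=2$ and $k=\CC$, this means that $g$ is conjugate to a polynomial or to $z^{-d}$. Our main result solves the classification problem for all non-exceptional maps.

\begin{theorem}\label{th:main}
Let $N, d\geq 2$, and let $k$ have characteristic $0$ or $p>d^N$. A non-exceptional map $f\in\poly{N}{d}(k)$ is PCF if and only if $g$ is PCF and
\[f(x)=F(x-a)+a\]
for some $a\in k^N$.
\end{theorem}

In other words, $f\mapsto g$ is a bijection between conjugacy classes of non-exceptional PCF maps of $\AA^N$ and conjugacy classes of PCF maps of $\PP^{N-1}$ with no totally invariant hypersurface. Some hypothesis on $g$ is needed, as one sees by taking a product of PCF polynomials in one variable.

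Ingram, Ramadas, and Silverman~\cite{irs} conjectured that PCF maps are not Zariski dense among the endomorphisms of $\PP^N$ when $N\geq 2$. This was proved over $\CC$ by Gauthier, Taflin, and Vigny~\cite{gtv}, who also treat $\poly{2}{d}$. More recently, Gauthier and Taflin~\cite{gt} have shown that the preperiodic subvarieties of bounded degree of a general $f\in\poly{N}{d}(\CC)$ lie in a single hypersurface. These arguments rest on arithmetic equidistribution and robust bifurcations, and they do not identify the Zariski open sets on which their conclusions hold. Theorem~\ref{th:main} gives non-density for polynomial maps in every dimension, with an explicit description.

\begin{corollary}\label{cor:closure}
Under the hypotheses of Theorem~\ref{th:main}, the non-exceptional maps form a non-empty Zariski open set $\mathcal{U}\subseteq\poly{N}{d}$. The PCF maps in $\mathcal{U}$ lie in the closed subvariety $\mathcal{V}\subseteq\mathcal{U}$ of translates of homogeneous maps, which has codimension $N\binom{N+d-1}{N}-N$. If $N=2$ and $k=\CC$, they are Zariski dense in $\mathcal{V}$.
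\end{corollary}

In another direction, Ingram~\cite{ingram} proved that there are no families of PCF maps when $g$ is the $d$th power map, and conjectured the same for every fixed $g$. In the non-exceptional case, Theorem~\ref{th:main} shows that there is at most one conjugacy class of PCF maps above a given $g$.

The remaining results concern exceptional maps of the plane. The most studied of these are the \emph{skew products}, that is, the maps in $\poly{2}{d}$ of the form $(p(x), q(x, y))$.

\begin{theorem}\label{th:skew}
Let $k$ have characteristic $0$. A skew product of degree $d\geq 2$ is PCF if and only if it is conjugate, by an affine change of coordinates, to one of the following:
\begin{enumerate}
\item $(p(x), Q(y))$, where $p$ and $Q$ are PCF polynomials;
\item $\left(x^d, x^{rd}Q(y/x^r)\right)$, where $0<r\leq 1$ is rational, and $Q$ is a PCF polynomial for which this expression is a polynomial in $x$ and $y$.
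\end{enumerate}
\end{theorem}

Previously, it was shown in~\cite{gtv} that PCF maps are not dense among the skew products with a given base $p$ which is neither a power map nor a Chebyshev polynomial. For $d=2$, Noytaptim and Zhong~\cite{nz} confined to an explicit locus the families of skew products in which PCF maps are dense. Theorem~\ref{th:skew} applies in every degree, and to individual maps.

In degree two we can remove all additional hypotheses.

\begin{theorem}\label{th:quadratic}
Let $k$ have characteristic $0$. A map $f\in\poly{2}{2}(k)$ is PCF if and only if it is conjugate, by an affine change of coordinates, to one of the maps in Table~\ref{table:quadratic}.
\end{theorem}

\begin{table}
\begin{center}
\begin{tabular}{@{}lll@{}} \toprule
& Map & Condition \\ \midrule
(a) & $F(x, y)$ homogeneous & $g$ is PCF\\
(b) & $(x^2+a,\ y^2+b)$ & $z^2+a$ and $z^2+b$ are PCF\\
(c) & $(y^2+a,\ x^2+b)$ & $(z^2+b)^2+a$ is PCF\\
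(d) & $(x^2,\ y^2+ax)$ & $z^2+a$ is PCF\\
(e) & $(x^2-2y,\ y^2+ax^2-a)$ & $z^2+a$ is PCF\\
(f) & $(x^2+ay,\ y^2-2x^2+a^2+a)$ & $z^2+a$ is PCF\\
(g) & $(x^2-2y,\ y^2-2x)$ & \\
(h) & $(y^2-2\omega x,\ x^2-2\omega^2y)$ & $\omega^3=1$\\ \bottomrule
\end{tabular}
\end{center}
\caption{The PCF quadratic endomorphisms of $\AA^2$\label{table:quadratic}}
\end{table}

The PCF maps of the form $(x^2+ax+by, y^2+cx+dy)$ with rational coefficients were found in~\cite{ingram}, by means of a height bound and a computer search.

We do not classify the exceptional PCF maps in general. The cases left open are the exceptional maps with $N\geq 3$, and those with $N=2$ and $d\geq 3$ which are not skew products. For the latter, Table~\ref{table:quadratic} suggests the following.

\begin{conjecture}
Let $f\in\poly{2}{d}(\CC)$ be PCF. Then some iterate $f^n$ is conjugate to a homogeneous map or a skew product, or else satisfies $f^n\circ\pi=\pi\circ(p_1\times p_2)$ for some polynomials $p_1, p_2$ and some finite map $\pi$ from $\AA^2$ or $\mathbb{G}_\mathrm{m}^2$ onto $\AA^2$.
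\end{conjecture}

The proof of Theorem~\ref{th:main} has two steps. First we show that $P$ meets $H$ transversally in codimension one. This uses the principle, exploited in~\cite{ingram}, that over a non-archimedean field the size of a polynomial is controlled by the size of its branch locus. Our field is that of Laurent series in a local equation for $H$, a setting used for superattracting germs by Dujardin, Favre, and Ruggiero~\cite{dfr}. Transversality provides vector fields which are tangent to $P$ and nearly radial. In the second step we pull these back by the iterates of $f$, and obtain an invariant vector field in the limit. That device is due to Buff, Epstein, and Koch~\cite{bek}, who used it to construct B\"ottcher coordinates at a superattracting point, assuming that such vector fields exist. Here their existence is a consequence of the PCF condition, and the limit is forced to be an affine vector field.

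Section~\ref{sec:local} contains the first step, and Section~\ref{sec:fields} contains the second, along with the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:closure}. In Section~\ref{sec:skew} we adapt both steps to weighted degrees and prove Theorem~\ref{th:skew}. Section~\ref{sec:quadratic} gives the calculations for Theorem~\ref{th:quadratic}.

\section{The post-critical locus at infinity}\label{sec:local}

In this section and the next, $k$ has characteristic $0$ or $p>d^N$. We start with the one-variable fact on which the estimates depend.

\begin{lemma}\label{lem:power}
Let $Q$ be a monic polynomial of degree $\delta\geq 1$ over an algebraically closed field of characteristic $0$ or $p>\delta$. If $Q$ vanishes at every root of $Q'$, then $Q=(z-z_0)^\delta$ for some $z_0$.
\end{lemma}

\begin{proof}
If $Q$ has $n$ distinct roots, then these account for exactly $\delta-n$ of the $\delta-1$ roots of $Q'$, counted with multiplicity. So $n=1$.
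\end{proof}

Let $(R, \mf)$ be a complete regular local $k$-algebra of dimension two, and fix $u\in\mf\setminus\mf^2$. For $\phi\in R$ not divisible by $u$, let $\mu(\phi)$ be the order of $\phi$ in the discrete valuation ring $R/uR$. Given $y$ with $\mf=(u, y)$, a real number $w>0$, and $a\in R$, set
\[\nu_{y, w}(a)=\sup\left\{t: a\text{ is in the ideal generated by the }u^iy^j\text{ with }i+wj\geq t\right\}.\]
This is unchanged if $u$ or $y$ is multiplied by a unit. For any coefficient field $\kappa\subseteq R$ we have $R=\kappa[[u, y]]$, and $\nu_{y, w}(a)$ is the least value of $i+wj$ among the monomials of $a$. In particular $\nu_{y, w}$ is a valuation, and
\begin{equation}\label{eq:adapted}
\nu_{y, w}(\phi)\leq w\mu(\phi).
\end{equation}
We say that $(y, w)$ is \emph{adapted} to $\phi$ if equality holds, and we define
\[\rho(\phi)=\sup\{w:\text{some pair }(y, w)\text{ is adapted to }\phi\}.\]
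This is the simplest case of Hironaka's characteristic polyhedron~\cite{hironaka}.

To interpret $\rho$, extend $\ord=\ord_u$ to an algebraic closure of $\kappa((u))$. By Weierstrass preparation, $\phi$ is a unit times $\prod_{i=1}^{\mu(\phi)}(y-\eta_i)$ with $\ord\eta_i>0$, and we call the $\eta_i$ the \emph{roots} of $\phi$. Any other choice of $y$ is a unit times $y-a$ for some $a\in u\kappa[[u]]$, and $(y-a, w)$ is adapted to $\phi$ exactly when $\ord(\eta_i-a)\geq w$ for all $i$. Thus $\rho(\phi)$ measures how tightly the roots cluster.

\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item\label{it:positive} We have $\rho(\phi)>0$.
\item\label{it:factor} If $\phi'$ divides $\phi$, then $\rho(\phi')\geq\rho(\phi)$.
\item\label{it:infinite} If $\phi$ is squarefree and $\rho(\phi)=\infty$, then $\mu(\phi)\leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims are clear from the description in terms of roots. If $\rho(\phi)=\infty$, then there are $a_n\in u\kappa[[u]]$ converging to every root of $\phi$. So all roots equal a single $a\in u\kappa[[u]]$, and $\phi$ is a unit times $(y-a)^{\mu(\phi)}$.
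\end{proof}

By a \emph{germ} we mean a triple $(R, u, \phi)$ as above, with $\phi$ squarefree. A \emph{morphism of germs} $(R', u', \phi')\to(R, u, \phi)$ of \emph{index} $\delta$ is a finite local homomorphism $\psi:R\to R'$, with separable residue field extension, such that
\begin{enumerate}
\item[(i)] $\psi(u)$ is a unit times $(u')^d$;
\item[(ii)] the map $R/uR\to R'/u'R'$ has ramification index $\delta$, where $\delta<p$ if $k$ has characteristic $p>0$;
\item[(iii)] $\phi'$ divides $\psi(\phi)$;
\item[(iv)] $\psi$ is unramified at every prime of $R'$ not containing $u'\psi(\phi)$.
\end{enumerate}
Conditions (iii) and (iv) say that the curve $\phi=0$ contains the image of the curve $\phi'=0$, as well as the critical values off $u=0$.

\begin{lemma}\label{lem:expansion}
For a morphism of germs as above, we have
\[\rho(\phi')\geq\frac{d}{\delta}\rho(\phi).\]
\end{lemma}

\begin{proof}
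Let $(y, w)$ be adapted to $\phi$, and let $\kappa$ be a coefficient field of $R$. By Hensel's Lemma, $\psi(\kappa)$ is contained in a coefficient field $\kappa'$ of $R'$, and after multiplying $u'$ by a unit we have $\psi(u)=c(u')^d$ with $c\in\kappa'$. Let $q=\psi(y)$, so that $\mu(q)=\delta$. Since $\delta$ is invertible, we may choose $y'$ with $R'=\kappa'[[u', y']]$ in such a way that the roots of $q$ sum to zero. Let $w'\in(0, \infty]$ be the least order of these roots, where now $\ord u'=1$. We claim that
\begin{equation}\label{eq:claim}
\delta w'\geq dw.
\end{equation}

We may suppose that $w'<\infty$. Let $\tau$ be a root of $q$ of order $w'$. The series $\tau^{-\delta}q(u', \tau z)$ has integral coefficients, and its reduction is a non-zero constant times a monic polynomial $Q(z)$ of degree $\delta$. The roots of $Q$ sum to zero and include $1$. By Lemma~\ref{lem:power} there is a $z_0$ with $Q'(z_0)=0$ and $Q(z_0)\neq 0$.

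The series $\partial q/\partial y'$ is a unit times $\prod_{j=1}^{\delta-1}(y'-\eta_j)$. Substituting $y'=\tau z$, we find that $\prod(z-\eta_j/\tau)$ has integral coefficients and reduces to $Q'/\delta$. Hence there is a root $\eta$ of $\partial q/\partial y'$ such that $\eta/\tau$ reduces to $z_0$, and for this root
\[\ord q(u', \eta)=\delta w'.\]
The map $a\mapsto(\partial a/\partial y')(u', \eta)$ is a non-zero derivation of $R'$, and it vanishes on $\psi(R)$ by the chain rule. So $\psi$ is ramified at the kernel of evaluation at $\eta$, and by (iv) we have $\psi(\phi)(u', \eta)=0$.

On the other hand, since $(y, w)$ is adapted to $\phi$, we may write $\phi$ as a unit times
\[y^\mu+\sum_{j<\mu}b_j(u)y^j,\qquad \ord_u b_j\geq w(\mu-j),\]
where $\mu=\mu(\phi)$. Apply $\psi$ and evaluate at $\eta$. If $\delta w'<dw$, then the first term has strictly smaller order than all the others, and so the sum is not zero. This proves~\eqref{eq:claim}.

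Now let $w''=dw/\delta\leq w'$, and $\nu=\nu_{y', w''}$. We have $\nu(\psi(u))=d$ and $\nu(\psi(y))=\delta w''=dw$, whence
\[\nu(\psi(\phi))\geq d\nu_{y, w}(\phi)=dw\mu=w''\mu(\psi(\phi)).\]
By~\eqref{eq:adapted}, the pair $(y', w'')$ is adapted to $\psi(\phi)$. The lemma follows from (iii) and Lemma~\ref{lem:rho}\eqref{it:factor}.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $\sigma$ be a self-map of a finite set $S$. Suppose given germs $G_s=(R_s, u_s, \phi_s)$ and morphisms $G_s\to G_{\sigma(s)}$ of index $\delta_s$, for $s\in S$. If the orbit of $s$ ends in a cycle $s_1, ..., s_n$ with $\delta_{s_1}\cdots\delta_{s_n}<d^n$, then $\mu(\phi_s)\leq 1$.
\end{lemma}

\begin{proof}
Applying Lemma~\ref{lem:expansion} around the cycle gives $\rho(\phi_{s_i})\geq\lambda\rho(\phi_{s_i})$ with $\lambda>1$. By Lemma~\ref{lem:rho}\eqref{it:positive} we must have $\rho(\phi_{s_i})=\infty$. Lemma~\ref{lem:expansion} then gives $\rho(\phi_s)=\infty$, and we apply Lemma~\ref{lem:rho}\eqref{it:infinite}.
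\end{proof}

We now return to a PCF map $f\in\poly{N}{d}$, with $N\geq 2$. We identify hypersurfaces in $\AA^N$ with their closures in $\PP^N$. Let $\phi\in k[x_1, ..., x_N]$ be a squarefree equation for $P$, and let $\Phi$ be its homogeneous part of top degree. The prime divisors $Z\subseteq H$ correspond to the irreducible forms $\pi_Z$, up to scalars.

\begin{lemma}\label{lem:transverse}
If $Z$ is not contained in a hypersurface $W\subseteq H$ with $g^{-1}(W)=W$, then $\pi_Z^2$ does not divide $\Phi$. In particular, $\Phi$ is squarefree if $f$ is not exceptional.
\end{lemma}

\begin{proof}
Let $S$ be the set of components of $P\cap H$. Since $f$ is finite and $f(P)\subseteq P$, the map $g$ sends $S$ to itself. For $Z\in S$, let $R_Z$ be the completed local ring of $\PP^N$ at the generic point of $Z$, and let $u_Z$ and $\phi_Z$ be local equations for $H$ and $P$. Reducedness is preserved by completion here, so this is a germ, and $\mu(\phi_Z)$ is the multiplicity of $\pi_Z$ in $\Phi$.

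Pulling back by $f$ gives a finite homomorphism $R_{g(Z)}\to R_Z$. The ramification index $\delta_Z$ of $g$ along $Z$ and the residue degree are at most $d^{N-1}$, which gives (ii) and separability. Condition (i) holds because $f^*H=dH$, condition (iii) because $P\subseteq f^{-1}(P)$, and condition (iv) because $f$ is \'etale away from $C\cup H\subseteq f^{-1}(P)\cup H$.

Comparing degrees in $g^*(g(Z))\geq\delta_ZZ$, we have
\[\delta_Z\deg Z\leq d\deg g(Z),\]
with equality only if $g^{-1}(g(Z))=Z$. So on a cycle of length $n$ the product of the $\delta_Z$ is at most $d^n$, and equality forces the union $W$ of the cycle to satisfy $g^{-1}(W)=W$. Any $Z$ whose orbit ends in such a cycle is contained in $W$. For all other $Z\in S$, Lemma~\ref{lem:cycle} applies.
\end{proof}

\section{Invariant vector fields}\label{sec:fields}

A derivation $\theta$ of the fraction field of a discrete valuation ring $(\Ocal, \mf)$ is \emph{regular} if $\theta(\Ocal)\subseteq\Ocal$, and \emph{logarithmic} if in addition $\theta(\mf)\subseteq\mf$. The next lemma is an algebraic form of the lifting lemma attributed to Arnol'd in~\cite{bek}.

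\begin{lemma}\label{lem:lifting}
Let $L/K$ be a finite separable extension of discretely valued fields, with separable residue field extension, and with ramification index $e$ invertible in the residue field. If $\theta$ is a logarithmic derivation of $K$, then its unique extension to $L$ is logarithmic. If $\theta$ is regular and $e=1$, then the extension is regular.
\end{lemma}

\begin{proof}
A regular derivation is continuous, so we may pass to completions. The valuation ring of an unramified extension has the form $\Ocal[t]$, where $h(t)=0$ for some $h\in\Ocal[z]$ with $h'(t)$ a unit. If $h^\theta$ is obtained by applying $\theta$ to the coefficients of $h$, then $\theta(t)=-h^\theta(t)/h'(t)$ is integral. This proves both claims when $e=1$. In general we may replace $K$ by its maximal unramified extension in $L$. The valuation ring of $L$ is then $\Ocal[t]$, where $t^e=\varpi$ is a uniformizer of $K$, and $\theta(t)/t=\theta(\varpi)/e\varpi$ is integral.
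\end{proof}

By a \emph{vector field} we mean a derivation $\theta=\sum\theta_i\,\partial/\partial x_i$ of $k(x_1, ..., x_N)$, which we identify with the column vector $(\theta_i)$. The degree of a rational function is that of its numerator minus that of its denominator, and we set
\[|\theta|=\max_i\deg\theta_i-1.\]
Let $\epsilon=\sum x_i\,\partial/\partial x_i$ be the Euler field. We call $\theta$ \emph{radial} if $|\theta-\epsilon|\leq -1$. Finally, define
\[T\theta=d\cdot(Df)^{-1}(\theta\circ f).\]
Thus $T\theta$ is $d$ times the unique derivation $\theta'$ with $\theta'(a\circ f)=\theta(a)\circ f$ for all rational functions $a$.

\begin{lemma}\label{lem:contraction}
We have $|T\theta|\leq d|\theta|$ for every $\theta$, and $T\theta$ is radial whenever $\theta$ is.
\end{lemma}

\begin{proof}
The map $F$ is finite of degree $d^N$, hence separable, and so $\det Df$ has degree exactly $N(d-1)$. The entries of $(Df)^{-1}$ therefore have degree at most $1-d$. Since $\deg(a\circ f)=d\deg a$, we get
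\[|T\theta|\leq d(|\theta|+1)+(1-d)-1=d|\theta|.\]
By Euler's identity, the entries of $d\cdot f-(Df)\epsilon$ have degree at most $d-1$. So $T\epsilon$ is radial, and the second claim follows from the first by linearity.
\end{proof}

Let $Z\subseteq H$ be a prime divisor. We say that $\theta$ is \emph{tangent at $Z$} if, for every prime divisor $Y\neq H$ of $\PP^N$ containing $Z$, the derivation $\theta$ is regular along $Y$, and is logarithmic along $Y$ when $Y\subseteq P$. Note that $Y$ contains $Z$ exactly when $\pi_Z$ divides the top-degree part of an equation for $Y$. So if $\theta$ is tangent at $Z$, each $\theta_i$ has a denominator whose top-degree part is prime to $\pi_Z$.

\begin{lemma}\label{lem:tangent}
Let $f$ be PCF and not exceptional, and let $Z\subseteq H$ be a prime divisor.
\begin{enumerate}
\item\label{it:exists} There is a radial vector field which is tangent at $Z$.
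\item\label{it:pullback} If $\theta$ is tangent at $g(Z)$, then $T\theta$ is tangent at $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z\not\subseteq P$, then $\epsilon$ is tangent at $Z$. Otherwise $\pi_Z$ divides $\Phi$ exactly once, by Lemma~\ref{lem:transverse}, and so there is an $i$ such that $\pi_Z$ does not divide $\partial\Phi/\partial x_i$. Let $m=\deg\phi$, and set
\[\theta=\epsilon-\frac{\epsilon(\phi)-m\phi}{\partial\phi/\partial x_i}\,\frac{\partial}{\partial x_i}.\]
The numerator has degree at most $m-1$, while the denominator has degree $m-1$ and top-degree part prime to $\pi_Z$. So $\theta$ is radial, and is regular along every $Y\neq H$ containing $Z$. Since $\theta(\phi)=m\phi$, it is tangent at $Z$.

For the second claim, let $Y\neq H$ be a prime divisor containing $Z$. Then $f(Y)\neq H$ contains $g(Z)$. The ramification index and residue degree of $f$ along $Y$ are at most $d^N$, so Lemma~\ref{lem:lifting} applies. If $f(Y)\subseteq P$, it shows that $T\theta$ is logarithmic along $Y$. If $f(Y)\not\subseteq P$, then $Y$ lies in neither $C$ nor $P$, and the lemma shows that $T\theta$ is regular along $Y$.
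\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The critical locus of $F$ is the cone over that of $g$, so $F$ is PCF if and only if $g$ is. It remains to show that a non-exceptional PCF map $f$ is a translate of $F$.

Every rational function has a unique expansion as a formal sum of homogeneous rational functions of decreasing degree. The denominators of the terms divide powers of the top-degree part of the original denominator. By Lemma~\ref{lem:contraction}, for every radial $\theta$ we have
\begin{equation}\label{eq:cauchy}
|T^n\theta-T^n\epsilon|\leq -d^n.
\end{equation}
Taking $\theta=T\epsilon$, we see that the expansions of the $T^n\epsilon$ converge term by term to a formal vector field $\xi$, with components
\[\xi_i=x_i+\sum_{j\leq 0}\xi_{i, j},\]
where $\xi_{i, j}$ is a homogeneous rational function of degree $j$.

Fix $i$, $j$, and a prime divisor $Z\subseteq H$, and take $n$ with $d^n>1-j$. By Lemma~\ref{lem:tangent}\eqref{it:exists} there is a radial field $\theta$ which is tangent at $g^n(Z)$, and by Lemma~\ref{lem:tangent}\eqref{it:pullback} the field $T^n\theta$ is tangent at $Z$. By~\eqref{eq:cauchy}, $\xi_{i, j}$ is the term of degree $j$ in the $i$th component of $T^n\theta$. So $\pi_Z$ does not divide the denominator of $\xi_{i, j}$.

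Since $N\geq 2$, every irreducible form is a scalar multiple of some $\pi_Z$. Hence $\xi_{i, j}$ is a polynomial, which is zero for $j<0$ and constant for $j=0$. That is, $\xi=x-a$ for some $a\in k^N$. Since
\[|T\xi-T^{n+1}\epsilon|\leq d\,|\xi-T^n\epsilon|\to-\infty,\]
we have $T\xi=\xi$. After conjugating by a translation we may take $a=0$, and this relation reads $(Df)\epsilon=d\cdot f$. By Euler's identity, the homogeneous part of $f$ of degree $j$ is killed by $d-j$. So $f=F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
If $W\subseteq H$ is a reduced hypersurface with $g^{-1}(W)\subseteq W$, then by counting components we see that $g^{-1}(W)=W$, and that $g$ permutes the components of $W$. The divisor $g^*W-W$ is then effective and bounded by the ramification divisor of $g$, which has degree $N(d-1)$. So $\deg W\leq N$. It follows that $f$ is exceptional if and only if there is a non-zero form $G$, of some degree $1\leq m\leq N$, such that $G\circ F$ divides $G^{dm}$. Since $G$ and the cofactor range over projective spaces, this is a closed condition on $f$.

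To see that $\mathcal{U}\neq\emptyset$, let $F=A\circ(x_1^d, ..., x_N^d)$, where the invertible linear map $A$ sends no coordinate hyperplane to a coordinate hyperplane. Suppose that $g^{-1}(W)=W$. Since $g^*W\neq W$, some component of $W$ is ramified, and so is a coordinate hyperplane. Its image $L\subseteq W$ is a hyperplane whose equation involves at least two variables. Multiplying one of them by a primitive $d$th root of unity gives a hyperplane $L'\neq L$ with $g(L')=g(L)$. This is impossible, because $g$ permutes the components of $W$.

The part of degree $d-1$ of $F(x-a)+a$ is $-\sum a_i\,\partial F/\partial x_i$. This is linear in $a$, and it vanishes only for $a=0$, as one sees by evaluating at $x=a$. So $\mathcal{V}$ is closed, with $N$-dimensional fibres over the space of leading forms $F$. The fibres of $\mathcal{U}$ have dimension $N\binom{N+d-1}{N}$. The remaining claims follow from Theorem~\ref{th:main}, and from the fact that PCF maps are Zariski dense among the rational maps of degree $d$ on $\PP^1_\CC$ (see~\cite{demarco}).
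\end{proof}

\section{Skew products}\label{sec:skew}

From now on $N=2$ and $k$ has characteristic $0$. Lemma~\ref{lem:transverse} gives no information at a totally invariant point of $g$, but it has a weighted version which often does. Let $m\geq 1$ and $s\geq 1$ be coprime, let $r=s/m$, and give $x$ and $y$ the weights $1$ and $r$. Call a monic polynomial of degree $d$ \emph{cyclic} if it has the form $(z-z_0)^d+z_0$.

\begin{lemma}\label{lem:weighted}
Let $f\in\poly{2}{d}$ have the form
\[f(x, y)=\left(x^d+\cdots,\ x^{rd}Q(y/x^r)+\cdots\right),\]
where the omitted terms have lower weight, and $Q$ is monic of degree $d$ and not cyclic. Let $P$ be a curve with $f(C)\subseteq P$ and $f(P)\subseteq P$, with squarefree equation $\phi$. Write
\[\phi(u^{-m}, zu^{-s})=u^{-e}\tilde{\phi}(u, z),\]
where $\tilde{\phi}\in k[u, z]$ is not divisible by $u$. Then the roots of $\tilde{\phi}(0, z)$ are simple. Moreover, if $x$ has a pole on a branch of $P$ on which $y^m/x^s$ has no pole, then the order of that pole is at most $m$.
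\end{lemma}

\begin{proof}
Let $\chi(u, z)=(u^{-m}, zu^{-s})$, a map which is \'etale where $u\neq 0$. In particular $\tilde{\phi}$ is squarefree. The series
\begin{equation}\label{eq:UV}
U=(f_1\circ\chi)^{-1/m}=u^d(1+O(u)),\qquad V=U^s\cdot(f_2\circ\chi)=Q(z)+O(u)
\end{equation}
lie in $k[z][[u]]$, and satisfy $\chi(U, V)=f(\chi(u, z))$. Since $\phi$ divides $\phi\circ f$, we find that $\tilde{\phi}$ divides $\tilde{\phi}(U, V)$, and so $Q$ maps the set $S$ of roots of $\tilde{\phi}(0, z)$ to itself.

For $z_0\in S$, consider the germ $(k[[u, z-z_0]], u, \tilde{\phi})$. Up to units and powers of $u$, the Jacobian determinant of $(U, V)$ is $(\det Df)\circ\chi$, and $\det Df$ divides a power of $\phi\circ f$. So $(U, V)$ defines a morphism from the germ at $z_0$ to the germ at $Q(z_0)$, whose index is the local degree of $Q$ at $z_0$. At most one point of $\AA^1$ has local degree $d$, and such a point is not fixed, because $Q$ is not cyclic. Lemma~\ref{lem:cycle} now gives the first claim.

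On a branch as in the second claim, set $u=x^{-1/m}$ and $z=yu^s$. Then $z$ is a root of $\tilde{\phi}(u, \cdot)$ with no pole, and so $z\in k[[u]]$ by Hensel's Lemma. The completed function field of the branch thus lies between $k((u^m))$ and $k((u))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:skew}]
A product is PCF exactly when both factors are. For a map of the second form, with $r=s/m$, the critical locus consists of the invariant line $x=0$ and the curves $Y_\zeta=\{(t^m, \zeta t^s)\}$ with $Q'(\zeta)=0$. We have $f(Y_\zeta)=Y_{Q(\zeta)}$, and $Y_\zeta$ determines $\zeta^m$. So such a map is PCF exactly when $Q$ is. It remains to put an arbitrary PCF skew product $f=(p(x), q(x, y))$ into one of the two forms.

We may assume that $p$ is monic, and that $q$ is monic in $y$. The curve $P$ consists of vertical lines together with the union $P_0$ of the forward images of the curve $\partial q/\partial y=0$. The point of $H$ where $x=0$ is totally invariant and is not on the latter curve, so it is not on $P_0$. Thus $P_0$ has a squarefree equation $\phi_0=y^\mu+\cdots$ of total degree $\mu\geq 1$. After adding a linear polynomial in $x$ to $y$, we may assume that the coefficient of $y^{\mu-1}$ in $\phi_0$ vanishes.

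Let $r\geq 0$ be the least rational number such that $y^\mu$ and $y^d$ have maximal weight among the monomials of $\phi_0$ and $q$, respectively. Then $r\leq 1$. If $r=0$, then $q$ does not involve $x$, and $f$ is a product. So suppose that $r=s/m>0$, and write the parts of $\phi_0$ and $q$ of top weight as $x^{r\mu}\Psi(y/x^r)$ and $x^{rd}Q(y/x^r)$. By the minimality of $r$,
\begin{equation}\label{eq:minimal}
(\Psi, Q)\neq(z^\mu, z^d).
\end{equation}

We claim that $Q$ is not cyclic. Suppose that $Q=(z-z_0)^d+z_0$. If $r\notin\ZZ$, then $Q$ has no term in $z^{d-1}$, and so $z_0=0$. In either case, the condition that $y/x^r$ take the value $z_0$ is well defined on branches where $x$ has a pole. It holds on all such branches of $\partial q/\partial y=0$, and it is preserved by $f$. Hence $\Psi=(z-z_0)^\mu$. Our normalization of $\phi_0$ forces $z_0=0$, contrary to~\eqref{eq:minimal}. We also have $\mu\geq 2$. Otherwise $P_0$ is the line $y=0$, so that $Q$ vanishes at $0$ and at its critical points, and Lemma~\ref{lem:power} again contradicts~\eqref{eq:minimal}.

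By Lemma~\ref{lem:weighted}, the roots of $\Psi$ are simple. So
\[\tilde{\phi}_0:=u^{s\mu}\phi_0(u^{-m}, zu^{-s})=\prod_{i=1}^\mu(z-a_i(u)),\]
where $a_i\in k[[u]]$, the $a_i(0)$ are distinct, and $\sum a_i=0$. In~\eqref{eq:UV} we now have $U\in k[[u]]$, while $V\in k[[u]][z]$ has degree $d$ in $z$, with leading coefficient a unit. By Lagrange interpolation there is an $A\in uk[[u]][z]$, of degree less than $\mu$, with $A(u, a_i)=ua_i'$ for all $i$. The derivation
\[\theta=u\frac{\partial}{\partial u}+A\frac{\partial}{\partial z}\]
of $k((u))[z]$ is then logarithmic along $\tilde{\phi}_0=0$. Its lift under $(U, V)$ is
\begin{equation}\label{eq:B}
\theta'=\alpha\frac{\partial}{\partial u}+B\frac{\partial}{\partial z},\qquad \alpha=\frac{U}{U'},\qquad B=\frac{A(U, V)-\alpha\,\partial V/\partial u}{\partial V/\partial z}.
\end{equation}
Here $\alpha/u$ is a unit of $k[[u]]$. The divisor $\tilde{\phi}_0=0$ is forward invariant and contains the critical values. So Lemma~\ref{lem:lifting}, applied at the maximal ideals of $k((u))[z]$, shows that $B$ is a polynomial in $z$ with $B(u, a_i)=\alpha a_i'$. In other words,
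\begin{equation}\label{eq:remainder}
B\equiv(\alpha/u)A\pmod{\tilde{\phi}_0}.
\end{equation}

Suppose that $A$ is congruent modulo $u^j$ to a polynomial of degree at most one in $z$, as is the case for $j=1$. Then the numerator of $B$ in~\eqref{eq:B} has degree at most $d$ modulo $u^{dj}$. The denominator has degree $d-1$ and leading coefficient a unit, so $B$ lies in $k[[u]][z]$ and has degree at most one modulo $u^{dj}$. By~\eqref{eq:remainder} the same is true of $A$. Iterating, we see that $A$ has degree at most one. Then so does $B$, and since $\mu\geq 2$ we obtain $\theta'=(\alpha/u)\theta$.

Because $\sum a_i=0$, the constant term of $A$ vanishes, and the $a_i$ all satisfy the same first-order homogeneous linear differential equation. Thus $a_i=c_ia(u)$, with $c_i\in k$ and $a(0)=1$. Now $\theta$ annihilates $z/a(u)$, so $\theta'$ annihilates $V/a(U)$, and therefore so does $\theta$. It follows that $V/a(U)$ is a polynomial in $z/a(u)$ with constant coefficients, and setting $u=0$ shows that this polynomial is $Q$. With $\eta(u)=u^{-s}a(u)$ and $x=u^{-m}$, we have shown that
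\[q(x, y)=\eta(U)\,Q(y/\eta(u)).\]
Comparing coefficients of $y^d$ gives $\eta(U)=\eta(u)^d$.

The roots of $\phi_0(x, \cdot)$ are the $c_i\eta$, and the $c_i$ are not all zero. So $\eta^l=h(x)$ is a non-constant polynomial for some $l\geq 1$, and $h\circ p=h^d$. The zeros of $h$ form a finite totally invariant subset of $\AA^1$ for $p$, and hence are a single point. Moving this point to the origin, we have $p=x^d$ and $\eta=x^r$, as required.
\end{proof}

\section{Quadratic maps}\label{sec:quadratic}

In this section we prove Theorem~\ref{th:quadratic}. Lemmas~\ref{lem:transverse} and~\ref{lem:weighted} bound the orders of poles on the components of $P$, while applying $f$ to a parametrized curve doubles these orders. So the resulting parametrizations must soon fail to be birational, and this imposes equations on the coefficients of $f$.

\begin{lemma}\label{lem:examples}
Each map in Table~\ref{table:quadratic} is PCF precisely when the condition listed there holds.
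\end{lemma}

\begin{proof}
Rows (a), (b), and (d) have been discussed above, and in row (c) the critical locus consists of the two axes, whose orbits are evident. Let $p(t)=t^2+a$. The maps in rows (e) and (f) satisfy $f\circ\pi=\pi\circ(p\times p)$, where
\[\pi(t_1, t_2)=(t_1+t_2,\ t_1t_2-a)\qquad\text{and}\qquad\pi(t_1, t_2)=(t_1t_2,\ t_1^2+t_2^2+a),\]
respectively. The critical locus of $\pi$ lies in $t_1^2=t_2^2$, which is forward invariant under $p\times p$. So $f$ is PCF if $p$ is. Conversely, the image under $\pi$ of $t_1=0$ is critical for $f$, and its orbit is finite only if $p$ is PCF.

The map in row (g) is a Chebyshev map. It sends its critical conic $xy=1$ to the curve parametrized by $(t^2+2t^{-1}, t^{-2}+2t)$, on which it acts by $t\mapsto t^2$. This curve is also preserved by $(x, y)\mapsto(\omega y, \omega^2x)$. So $(\omega(y^2-2x), \omega^2(x^2-2y))$ is PCF, and this map is diagonally conjugate to the one in row (h).
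\end{proof}

We will use two elementary remarks on parametrized curves $t\mapsto(X(t), Y(t))$, in which the roles of $X$ and $Y$ may be exchanged.

\begin{lemma}\label{lem:param}
\begin{enumerate}
\item\label{it:poly} Suppose that $X$ is a quartic polynomial with no term in $t^3$, and that $Y$ is a polynomial of degree one or two. If the parametrization is not birational, then $X$ and $Y$ are even.
\item\label{it:laurent} Suppose that $X\in k[t, t^{-1}]$ has a pole of order four at $\infty$ and of order at most two at $0$, and that $Y\in k[t, t^{-1}]$ has a pole of order four at $0$ and of order at most two at $\infty$. If the parametrization is not birational, then $X$ and $Y$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, $X$ and $Y$ are polynomials in some $t^2+\alpha t$, by L\"uroth's Theorem, and the coefficient of $t^3$ in $X$ forces $\alpha=0$. In the second case, $0$ and $\infty$ are the only points sent to $H$, and they have different images. So the map to the normalization of the image is totally ramified at both, and has the form $t\mapsto t^l$ with $l>1$ dividing $4$.
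\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quadratic}]
By Lemma~\ref{lem:examples}, it suffices to show that a PCF map $f$ is conjugate to one of the listed forms. By Theorem~\ref{th:main} we may assume that $g$ is conjugate to $z^2+c$ or to $z^{-2}$. By Theorem~\ref{th:skew}, skew products fall under (a), (b), or (d), so we may also assume that $f$ is not a skew product over either coordinate.

Suppose first that $g$ is conjugate to $z^2+c$. After an affine change of coordinates,
\[f(x, y)=(x^2+by+e,\ y^2+cx^2+hx+\ell),\]
with $b\neq 0$ and $(c, h)\neq(0, 0)$. The curve $C$ is given by $4xy=b(2cx+h)$. Lemma~\ref{lem:weighted}, with the coordinates exchanged, $r=1/2$, and $Q=z^2+b$, gives the first of the following statements. Lemma~\ref{lem:transverse} gives the second.
\begin{enumerate}
\item[(A)] On a branch of $P$ where $x^2/y$ has no pole, a pole of $y$ has order at most two.
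\item[(B)] If $c\neq 0$, then on a branch of $P$ where $y/x$ has no pole, a pole of $x$ is simple.
\end{enumerate}
If $h\neq 0$, then $C$ is parametrized by $(t, bc/2+\lambda/t)$, where $\lambda=bh/4$. We write $(X_n(t), Y_n(t))$ for the resulting parametrization of $f^n(C)$.

\emph{Case 1: $c\neq 0$ and $h\neq 0$.} As maps of $\PP^1$, the functions $X_1$ and $Y_1$ have degrees $3$ and $4$, so they give a birational parametrization. At $t=\infty$ we have $X_1\sim t^2$ and $Y_1\sim ct^2$, contradicting (B).

\emph{Case 2: $c=0$ and $h\neq 0$.} Here $X_1=t^2+b\lambda/t+e$ and $Y_1=\lambda^2/t^2+ht+\ell$. By (A), applied at $t=0$, the parametrization $(X_2, Y_2)$ is not birational, and so it is even by Lemma~\ref{lem:param}\eqref{it:laurent}. The odd parts of $X_2$ and $Y_2$ are
\[b(2\lambda+h)t+2be\lambda/t\qquad\text{and}\qquad 2h\ell t+h\lambda(2\lambda+b)/t.\]
Their vanishing gives $e=\ell=0$ and $b=h=-2$, which is row (g).

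\emph{Case 3: $c\neq 0$ and $h=0$.} Now $C$ consists of the lines $x=0$ and $y=bc/2$. The curve $(\alpha t+\beta, t^2+\gamma)$ is sent by $f$ to
\begin{multline*}
\big((\alpha^2+b)t^2+2\alpha\beta t+\beta^2+b\gamma+e,\\ t^4+(2\gamma+c\alpha^2)t^2+2c\alpha\beta t+\gamma^2+c\beta^2+\ell\big).
\end{multline*}
If the former curve lies in $P$, then (A) and Lemma~\ref{lem:param}\eqref{it:poly} force $\alpha\beta=0$. The image of $x=0$ is $(bt+e, t^2+\ell)$, and so $e=0$. After replacing $t^2$ by a new parameter and completing the square, the next image has the same form, with
\[\alpha=b(b+1),\qquad\beta=-b^2\left(\ell+\tfrac{1}{2}cb(b+1)\right).\]
For $b\neq -1$ we conclude that
\begin{equation}\label{eq:first}
\ell=-\tfrac{1}{2}cb(b+1).
\end{equation}
For $b=-1$, this curve is the line $x=-\ell$. Its image $(\ell^2-t, t^2+c\ell^2+\ell)$ lies in $P$, so $\ell=0$, and~\eqref{eq:first} holds in this case too.

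The line $y=bc/2$ is sent to the line $y=cx+\gamma$, where $\gamma=\ell-b^2c^2/4$, and this is sent to
\[\left(t^2+bct+b\gamma,\ (c^2+c)t^2+2c\gamma t+\gamma^2+\ell\right).\]
By (B) this parametrization is not birational, so the second coordinate is an affine function of the first. Thus $2c\gamma=bc(c^2+c)$, or
\begin{equation}\label{eq:second}
\ell=\tfrac{1}{4}b^2c^2+\tfrac{1}{2}bc(c+1).
\end{equation}
Subtracting~\eqref{eq:first} from~\eqref{eq:second} gives $bc(b+2)(c+2)=0$. If $b=-2$, then $\ell=-c$, which is row (e). If $c=-2$, then $\ell=b^2+b$, which is row (f).

Finally, suppose that $g$ is conjugate to $z^{-2}$. After an affine change of coordinates,
\[f(x, y)=(y^2+bx+e,\ x^2+hy+\ell),\]
and $C$ is given by $4xy=bh$. If $b=h=0$ we are in row (c), so by symmetry we may assume that $b\neq 0$. Lemma~\ref{lem:weighted} applies to the map $f^2$ and the curve $P$, with $r=1/2$ and $Q=(z^2+b)^2+h$. So on a branch of $P$ where $y^2/x$ has no pole, a pole of $x$ has order at most two.

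If $h=0$, then the second image of the critical line $y=0$ is parametrized by
\[\left(t^4+2\ell t^2+b^2t+\ell^2+be+e,\ (bt+e)^2+\ell\right).\]
This is birational by Lemma~\ref{lem:param}\eqref{it:poly}, a contradiction. So $h\neq 0$, and $C$ is parametrized by $(t, \lambda/t)$ with $\lambda=bh/4$. As in Case 2, the induced parametrization of $f^2(C)$ is even. The odd parts of its coordinates are
\[(2h\lambda+b^2)t+2h\ell\lambda/t\qquad\text{and}\qquad 2bet+\lambda(2b\lambda+h^2)/t.\]
Hence $e=\ell=0$, $h^2=-2b$, and $b^2=-2h$. That is, $b=-2\omega$ and $h=-2\omega^2$ with $\omega^3=1$, which is row (h).
\end{proof}

\end{document}
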